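# Twinning at Positive Temperature in a Frame-Indifferent Two-Well Lattice Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the equilibrium statistical mechanics of a class of $SO(2)$-invariant two-well Hamiltonians on a planar atomic lattice. We prove that, at every sufficiently low positive temperature, the thermodynamic free energy attains its minimum exactly on the quasiconvex hull of two thermally shifted, rank-one connected wells. Thus the crystal has a spontaneous strain, and its free energy is constant along the twinning segments. Moreover, mixtures of the two variants separate into ordered domains and carry a free energy of at least surface order. The proof is a Peierls argument that allows for massless phonons and for spatially varying rotations.

## 1 Introduction

The continuum theory of martensite [4, 5] rests on a postulate. Below the transformation temperature the free energy is minimized on a finite union of wells $SO(d)U_i$, and the macroscopic stress-free deformations form the quasiconvex hull of this union. Microscopic derivations have concentrated on zero temperature. Kitavtsev, Luckhaus and Rüland introduced a frame-indifferent two-well lattice Hamiltonian and obtained laminar ground states and their surface energy, first for atomic chains [20] and then for general planar deformations [21]. This parallels the continuum analysis of [11]. Compactness in any dimension was proved in [19]. In all these works the wells are simply the zeros of the energy. Whether the wells, and the twins between them, survive thermal fluctuations is a different question.

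At positive temperature, Kotecký and Luckhaus [22] showed that the free energy of general lattice models of elasticity exists and is quasiconvex. For a single well, Adams, Buchholz, Kotecký and Müller [1] proved by renormalization that it is uniformly convex for small symmetric strains at low temperature. For scalar fields with non-convex potentials see [8, 10, 12]. None of these works identifies the minimizers of the free energy for rank-one connected wells. The usual contour methods do not apply either. Eliminating the displacements leaves an interaction that decays like $|x|^{-2}$, whereas Pirogov–Sinai theory and its long-range extensions [2, 25, 29] need summability. Order in dipolar systems has been derived from reflection positivity [14, 17], which we do not have here.

In this paper we derive the two-well postulate from statistical mechanics, for planar Hamiltonians whose pure phases are polyconvex. Our main result, Theorem 2, states that for all large inverse temperatures $\beta$ the free energy $\mathcal F_\beta$, normalized to have minimum zero, satisfies
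$$\{\mathcal F_\beta=0\}=\big(SO(2)U_\beta\cup SO(2)\mathsf PU_\beta\mathsf P\big)^{qc}.$$
Here $\mathsf P$ is the lattice reflection exchanging the variants, and $U_\beta$ is close to the zero-temperature well. The identity is exact at fixed temperature, and the transformation strain need not be small. To our knowledge it is the first such result for a frame-indifferent Hamiltonian. Three difficulties arise that are absent at zero temperature:

- A pure phase contains droplets of the other variant of all sizes, so it is not log-concave. We take two copies of the system, condition on the union of their contours, and restore convexity scale by scale. Exchanging two copies on disagreement clusters goes back to [7, 26]. The hierarchy of clusters follows [15, 16], and convexification by partial integration appears in [6, 12].
- A domain can rotate and bend. We straighten it in a moving frame and show that this lowers its free energy, up to an error proportional to the size of its boundary.
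- No pointwise symmetry exchanges the variants, so a domain cannot be flipped. Instead we glue it into a sample of a restricted ensemble, in the spirit of [29], and use an entropy inequality.

The article is organized as follows:

- Section 2 introduces the Hamiltonians and collects standard tools.
- Section 3 shows that the pure phases are stiff on all length scales.
- Section 4 proves a Peierls estimate and identifies the minimizers of the free energy.
- Section 5 discusses the scope of the result.

## 2 Setting and Notation

Let $N$ be a power of two and $\Lambda=(\mathbb Z/N\mathbb Z)^2$. As in [20], we use the triangles with vertices $x,x+e_1,x+e_2$ and $x,x-e_1,x-e_2$. Two sites are neighbours if they share a triangle. Lattice functions are identified with their piecewise affine interpolations, and test fields are constant on triangles. The symbols $\langle\cdot,\cdot\rangle$, $\|\cdot\|$ and $\|\cdot\|_B$ refer to $L^2$ of the torus or of a subset $B$.

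Distances are measured in the maximum norm, a triangle being located at its centroid. We write $[Y]_r$ for the set of triangles within distance $r$ of $Y$. By $|\cdot|$ we denote the cardinality of a finite set or the area of a square.

Let $U_0=\operatorname{diag}(a,1/a)$ with $0<a\ne1$, and let $\mathsf P$ exchange $e_1$ and $e_2$. The two variants have energy densities $W_+$ and $W_-(F):=W_+(\mathsf PF\mathsf P)$. We assume:

- **(H1)** $W_+\in C^3(\mathbb R^{2\times2})$ has bounded second and third derivatives, and $W_+(RF)=W_+(F)$ for $R\in SO(2)$.
- **(H2)** $W_+(U_0)=0$ and $W_+\ge c\operatorname{dist}^2(\cdot,SO(2)U_0)$.
- **(H3)** $W_++\lambda\det$ is uniformly convex for some $\lambda\in\mathbb R$.
- **(H4)** $W_+-W_-$ is Lipschitz continuous.

Such densities exist for every $a$. Write $FU_0^{-1}$ as the complex map $z\mapsto pz+q\bar z$, so that $\det F=|p|^2-|q|^2$. Then
$$W^0_+(F)=|q|^2+\frac{(|p|^2-1)^2}{10(1+|p|^2)}$$
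satisfies (H1)–(H3) with $\lambda=\frac12$. To obtain (H4), put $W_+=\frac12(W_+^0+W_-^0)+\frac12\vartheta(|F|)(W_+^0-W_-^0)$. Here $\vartheta$ is a compactly supported cut-off, equal to one on a large interval $[0,r_0]$, with $|r\vartheta'|+|r^2\vartheta''|$ small.

Each atom carries a position $u(x)\in\mathbb R^2$ and a variant $\sigma_x=\pm1$. Let $\bar\sigma_t$ be the mean of $\sigma$ over the vertices of the triangle $t$, and let $\partial\sigma$ be the set of triangles on which $\sigma$ is not constant. For $J\ge0$ we define
$$H=\sum_th_t,\qquad h_t=\int_tW(\nabla u,\bar\sigma_t)\,dx+J\,1_{\{t\in\partial\sigma\}},\qquad W(F,s)=\tfrac{1+s}2W_+(F)+\tfrac{1-s}2W_-(F).$$
We also write $H_Y=\sum_{t\in Y}h_t$. Since the wells are disjoint, $h_t$ is bounded below on $\partial\sigma$ even for $J=0$. After rescaling $\beta$ we may assume $h_t\ge1$ there.

For $J=0$ the spins can be summed out. This gives a finite-range Hamiltonian in $u$ alone, with site energy
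$$-\beta^{-1}\log\big(e^{-\beta h^+_x}+e^{-\beta h_x^-}\big),\qquad h_x^\pm=\tfrac13\sum_{t\ni x}\int_tW_\pm(\nabla u).$$
It is of the type studied in [20], with a smoothed minimum of two one-well energies in place of their product. In particular, surface energy need not be added by hand.

We impose a mean deformation gradient $F$ by taking $u=Fx+\phi$ with $\phi$ periodic, and set
$$Z(F)=\sum_\sigma\int e^{-\beta H(Fx+\phi,\sigma)-N^{-10}|\bar\phi|^2}\,d\phi,\qquad \mathcal F_\beta(F)=\lim_{N\to\infty}\frac1{\beta N^2}\log\frac{\max Z}{Z(F)} .$$
Here $\bar\phi$ is the mean of $\phi$. The Gaussian factor only removes the invariance under adding constants. We denote by $dZ_F$ the unnormalized measure in this integral.

Constants $c,C$ depend only on $W_+$, and $o(1)$ denotes quantities that vanish as $\beta\to\infty$, uniformly in all other data. Throughout, $\beta$ is large and $N\ge N_0(\beta)$. We use the following standard facts.

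**(F1) Entropy.** Let $S(\pi)$ be the entropy with respect to Lebesgue and counting measure, and let $\operatorname{Ent}(\pi|\nu)$ be the relative entropy. Then $\log\mathbb E_\nu e^X=\sup_\pi(\mathbb E_\pi X-\operatorname{Ent}(\pi|\nu))$. If $\pi$ is translation invariant, its marginal on $V\subset\Lambda$ has entropy at least $|V|N^{-2}S(\pi)$. This is Shearer's inequality [23] for the cover by all translates of $V$.

**(F2) Log-concave measures.** Let $\nu\propto e^{-|\xi|^2/2+G(\xi)}d\xi$ with $0\le\Sigma:=D^2G\le\theta<1$. Let $\mathcal L\ge0$ be the operator of the Dirichlet form of $\nu$, acting componentwise. Then [18]
$$\operatorname{Cov}(X,Y)=\mathbb E\langle\nabla X,(1+\mathcal L-\Sigma)^{-1}\nabla Y\rangle .$$
For $X=Y$, dropping $\mathcal L$ gives the Brascamp–Lieb upper bound [9]. Lipschitz functions are sub-Gaussian with variance parameter $C_\theta\operatorname{Lip}^2$. Any law $\pi$ can be coupled to $\nu$ with $\mathbb E|\xi-\xi'|^2\le C_\theta\operatorname{Ent}(\pi|\nu)$ [3].

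**(F3) Discrete elliptic estimates.** Let $\mathbb A$ be a constant tensor that is positive definite after adding a multiple of $D^2\det$, or the identity. Suppose $\langle\mathbb A\nabla\zeta,\nabla\psi\rangle=0$ for all lattice functions $\psi$ supported in a square $Q$ of side $r$. Then $|\nabla\zeta|\le Cr^{-1}\|\nabla\zeta\|_Q$ on the concentric square of half the side. This follows from Caccioppoli's inequality for differences, cf. [28]. Moreover, let $\zeta$ be the periodic solution of $\langle\mathbb A(E+\nabla\zeta),\nabla\psi\rangle=0$ for all periodic $\psi$. By the Marcinkiewicz multiplier theorem, $E\mapsto\nabla\zeta$ is bounded on $L^p$ for $1<p<\infty$, uniformly in $N$.

**(F4) Rigidity.** On a square, $\|\nabla u-RU_0\|\le C\|\operatorname{dist}(\nabla u,SO(2)U_0)\|$ for some rotation $R$ [13]. We also use Korn's inequality in $L^{4/3}$ for maps whose mean gradient is symmetric.

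## 3 Sparse Configurations and Stiffness of the Pure Phases

### 3.1 Sparse Sets

Let $A$ be a large constant, to be fixed in the proof of Theorem 1, and put
$$\kappa=\frac1{20A^2},\qquad \ell_k=\beta^{A^k}\quad(k\ge-1).$$
Give a step between two triangles the length $|t-t'|^\kappa$, and add an auxiliary point at length $N^\kappa$ from every triangle. This defines a metric. Let $T_0(Y)$ be the length of a shortest closed tour through $Y$. Let $T(Y)$ be that of a shortest closed tour through $Y$ and the auxiliary point.

Both functions are monotone, $T$ is subadditive, and $T(Y)\ge\max\{2N^\kappa,|Y|/2\}$ for $Y\neq\emptyset$. Two tours can be joined at the extra cost $2\operatorname{dist}^\kappa$, and a tour costs at most twice a spanning tree. Cutting a square of side $r$ into about $n$ subsquares shows that $n$ points in it have a tour of length at most $Cn^{1-\kappa/2}r^\kappa$. Summing over the successive steps of a tour gives, for a large constant $C_0$,
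$$\sum_{Y\ne\emptyset}e^{-C_0T(Y)}\le e^{-N^\kappa}.\tag{3.1}$$

For a set of triangles $\Gamma\ne\emptyset$, partition the torus into the maximal dyadic squares $Q$ of side $r_Q\ge1$ such that $r_Q=1$ or $\operatorname{dist}(Q,\Gamma)\ge100r_Q$. We call them Whitney squares. Let $Q^*$ be the concentric square of side $15r_Q$. Then $\operatorname{dist}(Q,\Gamma)\le Cr_Q$, squares meeting $Q^*$ are comparable to $Q$, and the $Q^*$ have bounded overlap.

A set of $n$ points at mutual distance at least $r$ has $T\ge nr^\kappa$. Hence at most $Cr^{-\kappa}T(\Gamma)$ squares have side $r$, and
$$\sum_Q(1+\log r_Q)\le CT(\Gamma).\tag{3.2}$$
We use the dual norms
$$\|f\|_+^2=\sum_Qr_Q\|f\|_{L^4(Q)}^2,\qquad\|f\|_-^2=\sum_Qr_Q^{-1}\|f\|^2_{L^{4/3}(Q)},$$
which satisfy $\|f\|_-\le\|f\|\le\|f\|_+$.

**Definition 3.1.** Let $\mathcal D$ be a set of triangles.

- $\mathcal D$ is *sparse* if $\sqrt\beta|Y|\le T(Y)$ for all $Y\subset\mathcal D$.
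- $\mathcal D$ is *$\Gamma$-sparse* if $\sqrt\beta|Y|\le T(\Gamma\cup Y)-T(\Gamma)$ for all $Y\subset\mathcal D$. Such a set is sparse.
- For $k\ge0$, a *$k$-flaw* of $\mathcal D$ is a set $Y\subset\mathcal D$ with $\operatorname{diam}Y\le\ell_{k+1}^2$ and $\sqrt\beta|Y|-T_0(Y)\ge\ell_{k-1}$.

We put $b_{\mathcal D}(t)=\sum_k\ell_{k+1}^9\,1\{t\text{ is within distance }\ell_{k+1}^2\text{ of a }k\text{-flaw}\}$.

**Lemma 3.1.** *If $\mathcal D$ is sparse, the mean of $b_{\mathcal D}^2$ over the torus is at most $\beta^{-2}$. If $\mathcal D$ is $\Gamma$-sparse, the same holds on each Whitney square, and $b_{\mathcal D}=0$ on $[\Gamma]_{200}$.*

*Proof.* Let $Y_1,\dots,Y_n$ be a maximal family of disjoint $k$-flaws. Joining their tours gives
$$T\big(\textstyle\bigcup Y_i\big)\le\sum T_0(Y_i)+Cn^{1-\kappa/2}N^\kappa .$$
Sparseness yields $n\ell_{k-1}\le Cn^{1-\kappa/2}N^\kappa$, that is, $n\le CN^2\ell_{k+1}^{-40}$. Every $k$-flaw meets some $Y_i$, so the $k$-th term of $b_{\mathcal D}$ lives on at most $Cn\ell_{k+1}^4$ triangles. The mean of $b_{\mathcal D}^2$ is therefore at most $C\sum_k\ell_{k+1}^{-18}$.

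In the $\Gamma$-sparse case, a $k$-flaw $Y$ satisfies $\ell_{k-1}\le2\operatorname{dist}(Y,\Gamma)^\kappa$, so $\operatorname{dist}(Y,\Gamma)\ge c\ell_{k+1}^{20}$. This proves the last assertion. It also shows that the flaws contributing on $Q$ lie in $Q^*$. We then repeat the count with $r_Q$ in place of $N$. ∎

Joining the triangles of $\partial\sigma$ across edges with unlike spins decomposes $\partial\sigma$ into closed loops, the *contours*. If $\partial\sigma$ is sparse, each contour $\gamma$ has $\sqrt\beta|\gamma|\le|\gamma|+2N^\kappa$, so $|\gamma|\le N^\kappa$.

We call $\sigma$ *positive* if all its contours have at most $N^\kappa$ triangles and $\sigma_x=(-1)^{n(x)}$, where $n(x)$ counts the contours surrounding $x$. Let $\mathcal S$ be the set of positive configurations with sparse boundary. Every configuration with sparse boundary lies in $\mathcal S\cup-\mathcal S$.

Next we decompose a set $\mathcal D$ by scales. An *$r$-component* is a connected component with respect to steps of distance at most $r$. Put $\mathcal D^0=\mathcal D$. The *cores of level $k$* are the $\ell_{k+1}$-components of $\mathcal D^k$ with at most $\ell_k$ elements, and $\mathcal D^{k+1}$ is what remains of $\mathcal D^k$. Thus distinct cores of levels $j\le k$ are more than $\ell_{j+1}$ apart. The *block* of a core $K$ of level $k$ is the union of $[K]_{\ell_{k+1}/4}$ with all blocks of lower level that meet this set.

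**Lemma 3.2.** *Let $\sigma,\sigma'$ be positive, and let $\mathcal D=\partial\sigma\cup\partial\sigma'$ be contained in the union of three sparse sets $\mathcal D_i$. Then the cores exhaust $\mathcal D$, and the following hold.*

*(i) A block of level $k$ has diameter at most $\ell_{k+1}^2\le N^{1/10}$. If two distinct blocks meet, their levels differ and the lower one is contained in the higher one.*

*(ii) Outside the blocks, $\sigma=\sigma'=1$. Each component of $\{\sigma\ne\sigma'\}$ can be attached to a core $K$, of level $k$ say, so that all triangles touching the component lie in $[K]_{\ell_k}$.*

*(iii) If $t$ lies in the block $B$, then $\beta^2|B|^2\le\sum_ib_{\mathcal D_i}(t)$.*

*Proof.* Let $Y$ be an $\ell_{k+1}$-component of $\mathcal D^k$. For $1\le j\le k$ it is a union of $\ell_j$-components with more than $\ell_{j-1}$ elements each. Building a spanning tree scale by scale, we get
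$$T_0(Y)\le2|Y|\Big(\ell_1^\kappa+\sum_{j\ge1}\ell_{j+1}^\kappa/\ell_{j-1}\Big)\le\beta^{1/4}|Y|.\tag{3.3}$$
Since $\sqrt\beta|Y|\le3T(Y)$, it follows that $|Y|\le N^\kappa$. For $k\ge1$ we have $|Y|>\ell_{k-1}$. Hence the construction stops, and all levels that occur satisfy $\ell_{k+1}\le N^{1/20}$.

(i) By induction, the block of $K$ lies in $[K]_{\ell_{k+1}/3}$. This gives the diameter bound and the disjointness of blocks of equal level. Suppose a lower block meets the block of $K$ but not $[K]_{\ell_{k+1}/4}$. Then it meets one of the added blocks. By induction the two are nested, and it must be the smaller one.

(ii) Let $V_K$ be the set of sites surrounded by some contour of $\sigma$ or $\sigma'$ contained in $K$. The triangles touching $V_K$ lie in $[K]_{\ell_k}$, and both spins equal one outside $\bigcup V_K$. Given a component, choose $K$ of highest level such that $V_K$ meets it. Suppose an edge of the component left $V_K$. Its two triangles would lie in $K$, and they would touch $V_{K'}$ for another core $K'$ of level $j\le k$. This contradicts the separation of the cores.

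(iii) One of the sets $K\cap\mathcal D_i$ has at least $|K|/3$ elements. By (3.3) it is a $k$-flaw. Finally, $\beta^2|B|^2\le C\beta^2\ell_{k+1}^8\le\ell_{k+1}^9$. ∎

Taking $\sigma'\equiv1$, we see that for $\sigma\in\mathcal S$ the cluster of minus spins containing a site $x$ has at most $b_{\partial\sigma}(t)$ elements, for any $t\ni x$. In particular, minus spins have density at most $C\beta^{-2}$.

### 3.2 The Pure Phase

Let $Z(F;\mathcal S)$ be the partition function restricted to $\sigma\in\mathcal S$, and put
$$Z_*=\max_FZ(F;\mathcal S),\qquad\mathcal R=\max_FZ(F)/Z_* .$$
The maxima exist because $W$ is coercive. Let $U$ be a maximizer for $Z_*$. Let $\mu$ be the Gibbs measure with mean gradient $U$, and let $\mu_*=\mu(\cdot\,|\,\mathcal S)$, with expectation $\mathbb E_*$.

Taking $\sigma\equiv1$, $F=U_0$ and $|\phi|\le\beta^{-1/2}$ shows that $\log Z_*\ge-CN^2\log\beta$. The partition function at inverse temperature $\beta/2$ is at most $e^{CN^2}$. Jensen's inequality therefore gives $\mathbb E_*H\le CN^2\beta^{-1}\log\beta$.

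We now apply (F4) on the period cell, using the low density of minus spins. After a rotation, $U$ is symmetric and on each triangle
$$|U-U_0|^2+\mathbb E_*|\nabla\phi|^2\le C\beta^{-1}\log\beta .\tag{3.4}$$

The measure $\mu_*$ is invariant under translations and under $(\phi(x),\sigma_x)\mapsto(-\phi(-x),\sigma_{-x})$. These maps act transitively on triangles. Since $U$ is a maximizer, on each triangle
$$\mathbb E_*\nabla\phi=0,\qquad\mathbb E_*DW(U+\nabla\phi,\bar\sigma)=0.\tag{3.5}$$
We denote the elastic moduli and the anharmonic part of the stress by
$$\mathbb C=D^2W_+(U_0),\qquad\mathcal N=DW(U+\nabla\phi,\bar\sigma)-\mathbb C\nabla\phi .$$

The following theorem is conditional on a bound for $\mathcal R$. This bound is proved in Section 4.3 by a continuity argument.

**Theorem 1 (Stiffness).** *Assume $\mathcal R\le4$.*

*(i) For every field $f$, we have $\mathbb E_*\langle f,\nabla\phi\rangle^2\le C\|f\|^2/\beta$.*

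*(ii) Let $\pi$ be a law of $(\phi,\sigma)$ under which $\sigma$ is positive and $\partial\sigma\subset\mathcal D_1\cup\mathcal D_2$. Here the random set $\mathcal D_1$ is $\Gamma$-sparse, and $\mathcal D_2$ is sparse with a translation invariant law. Then*
$$\|\mathbb E_\pi\nabla\phi\|_-^2\le C\,(\operatorname{Ent}(\pi|\mu)+2)/\beta .$$

*(iii) If in addition $\mathbb E_\pi\|\nabla\phi\|_Q^2\le C\beta^{-1/2}|Q|$ for all Whitney squares, then*
$$\|\mathbb E_\pi\mathcal N\|_-^2\le o(1)\,(\operatorname{Ent}(\pi|\mu)+2)/\beta .$$

*Proof. Step 1: Two copies.* Call two pairs $(\sigma,\sigma')$ equivalent if they differ by exchanging the spins on some components of $\{\sigma\ne\sigma'\}$. For each edge, the number of copies in which its spins are unlike is constant on a class. Hence so are $\partial\sigma\cup\partial\sigma'$ and $|\partial\sigma|+|\partial\sigma'|$.

Fix a class containing a pair as in Lemma 3.2, and label its members by one sign $s_i$ per component. Let $\nu$ be $\mu\otimes\mu$ conditioned on this class. It is invariant under exchanging the two copies.

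The integral of $\det(U+\nabla\phi)$ does not depend on $\phi$, so we may add $\lambda\det$ to $W$. Let $\mathcal X$ be the space of gradients of periodic $\mathbb R^4$-valued lattice functions. Put $q=C_1\sqrt\beta(\nabla\phi,\nabla\phi')\in\mathcal X$ with $C_1$ large. By (H1), (H3) and (H4), the law of $(q,s)$ is proportional to $\exp(-\frac12\|q\|^2+\int\Psi(q,s))$, where on each triangle
$$0\le D^2\Psi\le\theta_{-1}<1,\qquad|D\Psi(q,s)-D\Psi(q,s')|\le C\sqrt\beta.\tag{3.6}$$
The constant $\theta_{-1}$ depends only on $W_+$. The function $\Psi$ depends on $s_i$ only on the triangles touching the $i$-th component.

*Step 2: Integrating out a block.* Let $\mathcal X_B\subset\mathcal X$ consist of the gradients of functions supported in $B$, and let $P_B$ be the orthogonal projection onto it. A field is *harmonic in $B$* if it agrees on $B$ with an element of $\mathcal X\ominus\mathcal X_B$.

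The signs *belonging* to a block $B$ are those attached to cores whose blocks lie in $B$. Fixing all other signs, and letting $\xi$ be a standard Gaussian in $\mathcal X_B$, we define
$$G_B(q)=\log\sum_{s\text{ belonging to }B}\mathbb E\exp\int_B\Psi(q+\xi,s).$$
This function is convex. We claim that if $B$ has level $k$ and $f$ is harmonic in $B$, then
$$D^2G_B(q)[f,f]\le\theta_k\|f\|_B^2,\qquad\theta_k:=\theta_{-1}+\sum_{j=0}^k\ell_j^{-1}\le\theta:=\tfrac12(1+\theta_{-1}).\tag{3.7}$$

We argue by induction on $k$. Let $K$ be the core of $B$. Let $M$ be the union of $[K]_{\ell_k}$ with the maximal proper sub-blocks that meet this set, so that $|M|\le C\ell_k^5$. Let $B_j$ be the other maximal proper sub-blocks. They are disjoint from $M$.

Denote by $\varsigma$ the signs that belong to $B$ but to no $B_j$. They affect $\Psi$ only on $M$. With $\xi$ a standard Gaussian in $\mathcal X'=\mathcal X_B\ominus\bigoplus_j\mathcal X_{B_j}$, we have
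$$G_B=\log\sum_\varsigma e^{\mathcal G_\varsigma},\qquad\mathcal G_\varsigma(q)=\log\mathbb Ee^{G'(q+\xi)},\qquad G'=\sum_jG_{B_j}+\int_{B\setminus\bigcup B_j}\Psi .$$
Let $\mathcal H$ be the space of fields on $B$ that are harmonic in every $B_j$. It contains $f$ and $\mathcal X'$. By induction, $\Sigma=D^2G'$ is at most $\theta_{k-1}$ on $\mathcal H$. Since $f\perp\mathcal X'$, the Brascamp–Lieb inequality gives
$$D^2\mathcal G_\varsigma[f,f]\le\mathbb E\sup_{\xi\in\mathcal X'}\big\{\Sigma[f+\xi,f+\xi]-\|\xi\|^2\big\}\le\theta_{k-1}\|f\|_B^2 .$$
The Hessian $D^2G_B[f,f]$ is an average of these quantities plus the variance of $D\mathcal G_\varsigma[f]$ in $\varsigma$. It remains to bound the oscillation of $D\mathcal G_\varsigma[f]$.

To pass from one value of $\varsigma$ to another, we interpolate $\Psi$ linearly, one triangle $t\in M$ at a time. This preserves (3.6). Let $\psi$ be the derivative of the increment of $\Psi$. It is a random field supported on $t$, with $\|\psi\|\le C\sqrt\beta$. Expanding the resolvent in (F2), we find that the derivative of $D\mathcal G[f]$ along the interpolation equals
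$$\sum_{n\ge0}\mathbb E\big\langle f,\big(\tilde\Sigma P_B(1+\mathcal L)^{-1}\big)^n\psi\big\rangle.\tag{3.8}$$
Here $\tilde\Sigma$ is the compression of $\Sigma$ to $\mathcal H$. We used that $P_B$ and the projection onto $\mathcal X'$ agree on $\mathcal H$, which contains $\psi$. The operator $\tilde\Sigma$ has norm at most $\theta$, and it couples different triangles only within a single $B_j$.

Choose $n_0$ with $\ell_{k+1}/16<2^{n_0}\ell_k^2\le\ell_{k+1}/8$. Let $L_0=[t]_{\ell_k^2}$, let $L_i=[t]_{2^i\ell_k^2}\setminus[t]_{2^{i-1}\ell_k^2}$ for $0<i<n_0$, and let $L_{n_0}$ be the rest of $B$. If $g$ is supported in $L_j$, then $P_Bg$ is harmonic inside this shell. Hence (F3) and self-adjointness give
$$\|1_{L_i}P_B1_{L_j}\|\le C2^{-|i-j|}.$$
Define the weight $m=2^{\delta i}$ on $L_i$, with $0<\delta\le\frac12$. Schur's test yields $\|mP_Bm^{-1}\|\le1+C\delta$. Each $B_j$ meets at most two adjacent shells, so $\|m\tilde\Sigma m^{-1}\|\le2^\delta\theta$.

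Fix $\delta$ with $2^\delta\theta(1+C\delta)<1$. Since $(1+\mathcal L)^{-1}$ is a contraction that commutes with $m$, the series (3.8) is bounded by $C\sqrt\beta\|m^{-1}f\|_B$. By (F3) again, $\|m^{-1}f\|_B\le C2^{-\delta n_0}\|f\|_B$. Summing over $t\in M$, the squared oscillation is at most
$$C\beta\ell_k^{10}(\ell_k^2/\ell_{k+1})^{2\delta}\|f\|_B^2 .$$
We fix $A=10/\delta$. Then this is at most $\ell_k^{-1}\|f\|_B^2$, which proves (3.7).

*Step 3: A transport inequality on one class.* From now on $B$ ranges over the maximal blocks, and $B(t)$ denotes the one containing $t$, or the empty set. Let $z$ be the projection of $q$ onto $\mathcal X\ominus\bigoplus\mathcal X_B$. By (3.7), the law of $z$ satisfies the hypothesis of (F2). Given $z$, the blocks are independent, and outside them $q=z$.

Let $X=\langle f,\nabla\phi\rangle$ or $X=\langle f,\mathcal N\rangle$, and let $X'$ be the same quantity for the second copy. Let $X_B$ be the contribution of $B$ to $\sqrt\beta X$. Its integrand is Lipschitz in $q$ and changes by at most $C\sqrt\beta|f|$ with the signs.

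Given $z$ and the signs, the field in $B$ satisfies (F2). Interpolating the potentials as above, we see that the conditional means of $X_B$ for different signs differ by at most $C\sqrt{\beta|B|}\,\|f\|_B$. Hence, given $z$, the variable $X_B$ is sub-Gaussian with variance parameter $C\beta|B|\|f\|_B^2$.

The same applies to $\int_B\dot z\cdot D\Psi$ for any direction $\dot z$. The covariance of these two variables controls the derivative of $\mathbb E_\nu[X_B|z]$. This function is therefore Lipschitz in $z|_B$ with constant $C\beta|B|\|f\|_B$.

Put $\omega=1$ for $X=\langle f,\nabla\phi\rangle$, and $\omega(p)=\min\{1,|p|+|U-U_0|\}$ for $X=\langle f,\mathcal N\rangle$. We claim that every law $\varpi$ on the class satisfies
$$|\mathbb E_\varpi(X-X')|^2\le\frac C\beta\operatorname{Ent}(\varpi|\nu)\;\mathbb E_\varpi\!\int|f|^2\big(\omega(\nabla\phi)^2+\omega(\nabla\phi')^2+\beta^2|B(t)|^2\big).\tag{3.9}$$
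Indeed, $\mathbb E_\varpi X'=\mathbb E_{\varpi'}X$, where $\varpi'$ is obtained by exchanging the copies and has the same relative entropy. Under both laws we replace each $X_B$ by $\mathbb E_\nu[X_B|z]$. By (F1) and the chain rule, the error is at most $C(\operatorname{Ent}(\varpi|\nu)\sum_B\beta|B|\|f\|_B^2)^{1/2}$.

What remains of $\sqrt\beta X$ is a function of $z$. By (F2), we can couple the two laws of $z$ with $\mathbb E\|z-z'\|^2\le C\operatorname{Ent}(\varpi|\nu)$. Outside the blocks all spins equal one. There, the difference quotient of the integrand between two gradients $p,p'$ is at most $C|f|(\omega(p)+\omega(p'))$. On the blocks we use the Lipschitz bound just proved. The Cauchy–Schwarz inequality gives (3.9).

*Step 4: Conclusion.* For $\omega=1$, (3.9) and (F1) imply
$$\mathbb E_\nu(X-X')^2\le\frac C\beta\int|f|^2\big(1+\beta^2|B(t)|^2\big).$$
We have $\mu_*\otimes\mu_*\le\mathcal R^2\mu\otimes\mu$, and we integrate the last bound over the classes that meet $\mathcal S\times\mathcal S$. This family is translation invariant. On each of its classes, the spatial mean of $\beta^2|B(t)|^2$ is at most one, by Lemmas 3.1 and 3.2. Together with (3.5) this gives (i).

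For (ii) and (iii), condition $\pi\otimes\mu_*$ on the classes, apply (3.9), and average. By the chain rule, the mean conditional relative entropy is at most $\operatorname{Ent}(\pi|\mu)+\log\mathcal R$. Moreover, $\mathbb E_*X'=0$ by (3.5).

By Hölder's inequality, the averaged integral in (3.9) is at most $\|f\|_+^2$ times the largest root mean square of the bracket on a Whitney square. The block term contributes $o(1)$, by Lemma 3.2(iii), Lemma 3.1 and translation invariance. In case (iii), the $\omega$ terms also contribute $o(1)$, by assumption and by (3.4). Duality concludes the proof. ∎

## 4 The Two-Well Structure of the Free Energy

### 4.1 Setup and Statement of the Result

For a compact set $\mathcal K$ of matrices, $\mathcal K^{qc}$ denotes its quasiconvex hull. It coincides with the zero set of the quasiconvex envelope of $\operatorname{dist}^2(\cdot,\mathcal K)$ [24].

**Theorem 2 (Twinning at positive temperature).** *Assume (H1)–(H4). There is $\beta_0$ such that for all $\beta\ge\beta_0$ and $J\ge0$ the free energy $\mathcal F_\beta$ exists, and there is a symmetric matrix $U_\beta$ with $|U_\beta-U_0|^2\le C\beta^{-1}\log\beta$ for which the following holds. Put*
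$$\mathcal K_\beta=SO(2)U_\beta\cup SO(2)\mathsf PU_\beta\mathsf P .$$

*(i) $\mathcal F_\beta(F)=0$ if and only if $F\in\mathcal K_\beta^{qc}$.*

*(ii) For every $F$,*
$$\liminf_{N\to\infty}\frac1N\log\frac{\max Z}{Z(F)}\ge c\operatorname{dist}(F,\mathcal K_\beta).$$

*(iii) For $F\in\mathcal K_\beta^{qc}$ and all $x,y\in\mathbb Z^2$, the Gibbs measures with mean gradient $F$ satisfy*
$$\liminf_{N\to\infty}\mathbb E[\sigma_x\sigma_y]\ge1-C\beta^{-2}.$$

**Remark 4.1.** The two wells are rank-one connected across the normals $e_1\pm e_2$, and by [5, 27]
$$\mathcal K_\beta^{qc}=\{F:\ \det F=\det U_\beta,\ |F(e_1\pm e_2)|\le|U_\beta(e_1\pm e_2)|\}.$$
Statement (i) does not follow from continuity as $\beta\to\infty$. A priori, thermal fluctuations could select a single orbit inside the zero-temperature hull, for instance a mirror-symmetric one.

### 4.2 Auxiliary Results

In this subsection we assume $\mathcal R\le4$ and fix $\Gamma\ne\emptyset$. For a lattice function $v$, let $v_Q$ be its mean over the sites of the half-open square $Q$, and let $x_Q$ be the mean of these sites.

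Let $\chi_Q$ be a partition of unity on the sites, with $|\nabla\chi_Q|\le C/r_Q$. We require that $\chi_Q$ vanish at distance at least $r_Q$ from the sites of $Q$. Within distance $150$ of $\Gamma$ all Whitney squares are unit squares, and there $\sum\chi_Qv_Q=v$.

Let $V\subset\Lambda$ be such that every triangle with vertices in both $V$ and $V^c$ belongs to $\Gamma$. A *piece* is a law $\pi$ of $(\phi,\sigma)$ on $V$ such that, almost surely:

- $|\phi|\le N^2$ everywhere, and $|\phi|\le2\beta^{-1/2}$ within distance $150$ of $\Gamma$;
- $\sigma$ is the restriction of a positive configuration with $\Gamma$-sparse boundary.

Let $H_V$ be the energy of $(Ux+\phi,\sigma)$ on the triangles with all vertices in $V$. We define the excess free energy $\mathsf x(\pi)$ by
$$\beta\,\mathsf x(\pi)=\beta\,\mathbb E_\pi H_V-S(\pi)+\frac{|V|}{N^2}\log Z_*+\beta^{1/4}T(\Gamma).\tag{4.1}$$

**Lemma 4.1 (Gluing).** *For every piece $\pi$ there is a law $\hat\pi$ of $(\hat\phi,\hat\sigma)$ on $\Lambda$, as in Theorem 1(ii), with*
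$$\operatorname{Ent}(\hat\pi|\mu)+\tfrac12\beta^{1/4}T(\Gamma)\le\beta\,\mathsf x(\pi).\tag{4.2}$$
*On $V$ we have $\hat\sigma=\sigma$ and $\hat\phi=\phi+w$, where $w$ is independent of $(\phi,\sigma)$, $\mathbb E\nabla w=0$, and $\mathbb E\|\nabla w\|_Q^2\le C/\beta$. On triangles not contained in $V$, we have $\mathbb E|\nabla\hat\phi|^2\le C\beta^{-1}\log\beta$. Moreover,*
$$\sum_{Q\subset V}r_Q^{-2}\,\mathbb E_\pi\sum_{x\in Q}|\phi(x)-\phi_Q|^2\le C\,\mathsf x(\pi).\tag{4.3}$$

*Proof. Step 1: The construction.* Let $(\phi',\sigma')$ be an independent sample of $\mu_*$, and put $w=\sum\chi_Q\phi'_Q$. For nearby squares, $\phi'_Q-\phi'_{Q'}$ has components of the form $\langle f,\nabla\phi'\rangle$ with $\|f\|\le C$. Hence Theorem 1(i) gives the bound on $w$.

Let $Y$ be the union of the minus clusters of $\sigma'$ that touch $\Gamma$. Let $\sigma''$ equal one on $Y$ and $\sigma'$ elsewhere. Off $V$ we put $(\hat\phi,\hat\sigma)=(\phi',\sigma'')$.

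Both $\sigma$ and $\sigma''$ equal one on $\Gamma$. Hence every contour of $\hat\sigma$ is a contour of $\sigma$ or of $\sigma'$. Since its minus spins have low density, $\hat\sigma$ is positive. Near $\Gamma$ we have $\hat\phi=\phi'+O(\beta^{-1/2})$, so (3.4) gives the bound on $\nabla\hat\phi$.

*Step 2: Energy and entropy.* By Lemma 3.1, the minus cluster $Y_x$ of $\sigma'$ at a site $x$ has $\mathbb E_*|Y_x|^2\le C\beta^{-2}$. Translation invariance and the Cauchy–Schwarz inequality give
$$\mathbb E\sum_{t\text{ touching }Y}(1+|\nabla\phi'|_t)\le C|\Gamma|/\beta .$$
By (H4), erasing $Y$ thus raises the mean energy by at most $C|\Gamma|/\beta$. There are at most $C^{n+|\Gamma|}$ possible sets $Y$ of size $n$, so $Y$ has entropy at most $C|\Gamma|$.

Adding $w$ raises $\mathbb EH_V$ by at most $C\mathbb E\|\nabla w\|^2$, because the linear term has mean zero. With (3.2) and (3.4) we obtain
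$$\beta\,\mathbb E_{\hat\pi}H\le\beta\,\mathbb E_\pi H_V+\frac{|V^c|}{N^2}\,\beta\,\mathbb E_*H+C\log\beta\;T(\Gamma).$$
Given $(\phi',\sigma')$, the configuration on $V$ is a translate of the piece. Conditioning decreases entropy, so (F1) yields
$$S(\hat\pi)\ge S(\pi)+\frac{|V^c|}{N^2}S(\mu_*)-C|\Gamma| .$$
The term $N^{-10}|\bar\phi|^2$ has bounded expectation under both $\mu_*$ and $\hat\pi$. Now (4.2) follows from $\log Z_*=S(\mu_*)-\beta\mathbb E_*H+O(1)$ and $Z(U)\le4Z_*$.

*Step 3: Second moments.* Let $\pi_0$ be the piece minimizing $\mathsf x$. It is a restricted Gibbs measure, and $\beta\mathsf x(\pi)=\beta\mathsf x(\pi_0)+\operatorname{Ent}(\pi|\pi_0)$. We apply Theorem 1(ii) and (4.2) to all pieces and use (F1). For $f$ supported in the triangles of $V$ this gives
$$\log\mathbb E_{\pi_0}e^{\sqrt\beta\langle f,\nabla\phi\rangle}\le C\|f\|_+^2+\beta\,\mathsf x(\pi_0).$$

Fix $j\ge1$, and let $n_j$ be the number of squares $Q\subset V$ with $r_Q\ge2^j$. Cut each of them into $4^j$ dyadic squares $Q'$. Let $X_{Q'}$ be the difference between $\phi_{Q'}$ and the mean of $\phi$ over the dyadic parent of $Q'$. For vectors $\xi_{Q'}$ we can write
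$$\sum\xi_{Q'}\cdot X_{Q'}=\langle f,\nabla\phi\rangle,\qquad\|f\|_+^2\le C2^j\sum_Q\Big(\sum_{Q'\subset Q}|\xi_{Q'}|^4\Big)^{1/2}.$$
Take $\xi=\eta2^{-j/2}g$, with $g$ standard Gaussian and $\eta$ a small constant, and average over $g$. The $\ell^4$ norm of $2\cdot4^j$ standard Gaussians is a $1$-Lipschitz function with mean at most $C2^{j/2}$. Gaussian concentration therefore gives
$$\log\mathbb E_{\pi_0}\exp\Big(\tfrac12\eta^22^{-j}\beta\sum|X_{Q'}|^2\Big)\le C2^jn_j+\beta\,\mathsf x(\pi_0).$$
By (F1), $\mathbb E_\pi\sum|X_{Q'}|^2\le C2^j\mathsf x(\pi)+C4^jn_j/\beta$. By the Haar expansion, the left side of (4.3) is the sum of these expectations with weights $4^{-j}$. Since $\sum_jn_j\le CT(\Gamma)\le\beta\mathsf x(\pi)$, this proves (4.3). ∎

We call $(u,\sigma)$ *$\Gamma$-clean* if
$$\sqrt\beta\,H_Y\le T(\Gamma\cup Y)-T(\Gamma)\qquad\text{for all }Y\text{ disjoint from }\Gamma .$$
In this case $\partial\sigma\setminus\Gamma$ is $\Gamma$-sparse. In particular it stays away from $\Gamma$, so it consists of whole contours. Let $\sigma^\circ\in\mathcal S$ have exactly these contours, and call $\tau=\sigma\sigma^\circ$ the *domain pattern*. It satisfies $\partial\tau\subset\Gamma$.

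Put $U_+=U$ and $U_-=\mathsf PU\mathsf P$, and let $\tau_t$ be the majority value of $\tau$ on $t$. We define
$$I(F,\tau)=|\partial\tau|+\inf_{\Phi-Fx\text{ periodic}}\ \sum_t\int_t\operatorname{dist}^2(\nabla\Phi,SO(2)U_{\tau_t}).$$

**Proposition 4.2 (Peierls estimate).** *Let $\mathcal A$ be the set of $\Gamma$-clean configurations with domain pattern $\tau$. Then, for every $F$,*
$$\int_{\mathcal A}e^{\beta H_\Gamma/2}\,dZ_F\le Z_*\exp\big(o(1)\sqrt\beta\,T(\Gamma)-c\,I(F,\tau)\big).$$

*Proof.* Put $\epsilon=\beta^{-1/4}$.

*Step 1: Fixing the coarse data.* Round each $u_Q$ in the period cell to the grid $\beta^{-1/2}\mathbb Z^2$. By invariance under adding constants, we may drop the Gaussian factor and prescribe the rounded value on one square. This costs a factor $C\beta N^{10}$.

Cleanness gives $H_{Q^*\setminus\Gamma}\le C\epsilon^2|Q|$. Hence adjacent squares satisfy $|u_Q-u_{Q'}|\le Cr_Q(1+H_{Q^*\cap\Gamma})$. Consider the weight $\exp(-c\sum|u_Q-u_{Q'}|/r_Q)$, where the sum runs along a spanning tree of the squares. For small $c$ it is at least $e^{-H_\Gamma-CT(\Gamma)}$. Its sum over all rounded values is at most $\prod_Q(C\beta r_Q^2)$.

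By (3.2), up to a factor $e^{C\log\beta\,T(\Gamma)}$, it therefore suffices to fix the rounded values and to bound the integral of $e^{-\beta H+(\beta/2+1)H_\Gamma}$ over the corresponding part of $\mathcal A$. Let $\pi$ be the normalized measure. Call the triangles outside $[\Gamma]_{100}$ *kept*. The logarithm of the integral is at most
$$S(\pi)-\beta\,\mathbb EH_{\rm kept}-\mathbb EH_\Gamma .\tag{4.4}$$

*Step 2: The moving frame.* Put $\bar u=\mathbb Eu$. Call $Q$ *inner* if $\operatorname{dist}(Q,\Gamma)\ge50$. Then $Q^*$ does not meet $\Gamma$, and $\tau$ is constant on $Q^*$. Let $R_Q$ be the rotation in the polar decomposition of the mean of $\nabla\bar u\,U_\tau^{-1}$ over $Q^*$.

By cleanness, Lemma 3.1, (3.4) and (F4), for each configuration $\nabla u$ is within $C\epsilon r_Q$ of some $RU_\tau$ in $L^2(Q^*)$. The rounded means on $Q$ and on a neighbouring square determine $R$ up to $C\epsilon$. Thus all configurations under consideration satisfy
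$$\|\nabla u-R_QU_\tau\|_{Q^*}\le C\epsilon r_Q .$$
On the remaining squares put $R_Q=\mathrm{Id}$. Viewing rotations as complex numbers, we define on the sites
$$\Phi=\sum_Q\chi_Q\big(\bar u_Q+R_QU_\tau(x-x_Q)\big),\qquad\rho=\frac{\sum\chi_QR_Q}{|\sum\chi_QR_Q|},\qquad\phi=\rho^{-1}(u-\Phi).$$
The maps $\Phi-Fx$, $\rho$ and $\phi$ are periodic, and $\Phi=\bar u$ within distance $150$ of $\Gamma$. The change of variables $u\mapsto\phi$ is an isometry at each site. Let $\pi_\pm$ be the law of $(\phi,\sigma^\circ)$ on $\{\tau=\pm1\}$. Then $S(\pi)\le S(\pi_+)+S(\pi_-)$.

We now treat $V=\{\tau=1\}$. The other phase is handled by reflection. For inner squares in $V$ put
$$\alpha_Q=r_Q^{-3/2}\|\nabla\bar u-R_QU\|_{L^{4/3}(Q^*)}\le C\epsilon,\qquad\mathsf A=\sum_Q\alpha_Q^2|Q| .$$
Let $\hat\alpha_Q$ be the maximum of $\alpha$ over the boundedly many inner squares near $Q$. Then $\sum\hat\alpha_Q^2|Q|\le C\mathsf A$.

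For a triangle $t$, let $\rho_t$ be the value of $\rho$ at a fixed vertex of $t$. Put $E=\rho_t^{-1}\nabla\Phi-U$ on the kept triangles of $V$, and $E=0$ elsewhere. By Poincaré's inequality and the discrete product rule, on a kept triangle $t\subset Q$ of $V$ we have
$$\rho_t^{-1}\nabla u=U+E+\nabla\phi+\mathsf r,\qquad|E|+r_Q|\nabla\rho|\le C\hat\alpha_Q,\qquad|\mathsf r|\le C\frac{\hat\alpha_Q}{r_Q}\max_t|\phi| .\tag{4.5}$$
Moreover, $\|\nabla\phi\|_Q+r_Q^{-1}\|\phi\|_Q\le C\epsilon r_Q$ on $V$. In particular, $\pi_+$ is a piece. Let $\mathsf x=\mathsf x(\pi_+)$, let $\hat\pi$ be the glued law, and put $\bar q=\mathbb E\nabla\hat\phi$. By (4.2), any error of size $T(\Gamma)\beta^{-1}\log\beta$ is $o(1)\mathsf x$.

The mean of $u-\Phi$ on $Q$ is $O(\beta^{-1/2}+r_Q\hat\alpha_Q)$, and $\rho$ varies by $O(\epsilon)$ on $Q$. Therefore (4.3) gives
$$\sum_{Q\subset V}r_Q^{-2}\,\mathbb E\|\phi\|_Q^2\le C(\mathsf A+\mathsf x).\tag{4.6}$$

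*Step 3: Expansion of the energy.* The law $\hat\pi$ satisfies the hypothesis of Theorem 1(iii). For a deterministic field $p$, Taylor's formula shows that replacing $\nabla\hat\phi$ by $\nabla\hat\phi+p$ changes the mean energy by
$$\langle\mathbb C\bar q,p\rangle+\tfrac12\langle\mathbb Cp,p\rangle+o(1)\big(\|p\|_+^2+\mathsf x\big)+O\Big(\int|p|^3\Big).\tag{4.7}$$
Indeed, the linear term is $\langle\mathbb C\bar q+\mathbb E\mathcal N,p\rangle$, and Theorem 1(iii) controls $\mathbb E\mathcal N$. The Hessian differs from $\mathbb C$ by at most $C\min\{1,|\nabla\hat\phi|+\epsilon+1_{\{\hat\sigma\not\equiv1\text{ on }t\}}\}$. This has small mean square on each Whitney square, so Hölder's inequality applies.

By frame indifference, the energy of $u$ on a kept triangle is that of the right side of the first identity in (4.5). Both the stress at $U+E+\nabla\phi$ and $\mathsf r$ have $L^2(Q)$ norm at most $C\epsilon r_Q$. Hence, by (4.5) and (4.6), discarding $\mathsf r$ changes the mean energy by at most $C\epsilon(\mathsf A+\mathsf x)$.

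Replacing $\phi$ by $\hat\phi$ changes it by $O(\mathbb E\|\nabla w\|^2)$. The triangles of $V$ that are not kept contribute at most $C|\Gamma|\beta^{-1}\log\beta$ to $H_V$. Finally, $\|E\|_+^2\le C\mathsf A$ and $\int|E|^3\le C\epsilon\mathsf A$. Put
$$\mathsf G=\mathsf x+\langle\mathbb C\bar q,E\rangle+\tfrac12\langle\mathbb CE,E\rangle .$$
Then (4.1) and (4.7) with $p=E$ yield
$$\beta\,\mathbb EH_{{\rm kept}\cap V}-S(\pi_+)+\frac{|V|}{N^2}\log Z_*\ge\beta\big(\mathsf G-o(1)(\mathsf A+\mathsf x)\big)-\beta^{1/4}T(\Gamma).\tag{4.8}$$

*Step 4: Positivity of $\mathsf G$.* Let $\zeta$ be the periodic function with mean zero such that $\mathbb C(E+\nabla\zeta)$ is orthogonal to all periodic gradients. By (F3), $\int|\nabla\zeta|^3\le C\epsilon\mathsf A$.

For a square $Q$, split $E$ into its parts inside and outside $Q^*$. We apply the $L^4$ bound to the first part and the interior estimate to the second. This gives
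$$\|\nabla\zeta\|_{L^4(Q)}\le C\|E\|_{L^4(Q^*)}+Cr_Q^{-1/2}\|\nabla\zeta\|_{Q^*}.$$
Hence $\|\nabla\zeta\|_+^2\le C\mathsf A$.

Now apply Theorem 1(ii) to the law of $(\hat\phi-\zeta,\hat\sigma)$. It has the same entropy as $\hat\pi$, and its energy is given by (4.7) with $p=-\nabla\zeta$. Thus
$$c\|\bar q-\nabla\zeta\|_-^2\le\mathsf x-\langle\mathbb C\bar q,\nabla\zeta\rangle+\tfrac12\langle\mathbb C\nabla\zeta,\nabla\zeta\rangle+o(1)(\mathsf A+\mathsf x).$$
Since $\bar q$ is a gradient, the first three terms on the right add up to $\mathsf G-\frac12\langle\mathbb C(E+\nabla\zeta),E+\nabla\zeta\rangle$. By (H2), $\mathbb Cp\cdot p\ge c|\operatorname{sym}(pU_0^{-1})|^2$. We conclude that
$$\mathsf G\ge c\,\mathsf s-o(1)(\mathsf A+\mathsf x),\qquad\mathsf s:=\big\|\operatorname{sym}\big((E+\bar q)U_0^{-1}\big)\big\|_-^2 .\tag{4.9}$$

*Step 5: Korn's inequality.* Let $Q\subset V$ be such that $Q^*$ is kept. The field $p=R_Q^{-1}\nabla\bar u-U$ is a gradient, and the mean of $pU^{-1}$ over $Q^*$ is symmetric. Taking expectations in (4.5) gives
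$$\rho_t^{-1}R_Q(U+p)=U+E+\bar q+\mathbb E\mathsf r .$$
The rotation $\rho_t^{-1}R_Q$ has angle $O(\hat\alpha_Q)$, so its symmetric part is $\mathrm{Id}+O(\hat\alpha_Q^2)$. Korn's inequality in the coordinates $Ux$ therefore yields
$$\alpha_Q\le Cr_Q^{-3/2}\big\|\operatorname{sym}\big((E+\bar q)U_0^{-1}\big)\big\|_{L^{4/3}(Q^*)}+C\epsilon\,\hat\alpha_Q .$$
The other inner squares are at most $C|\Gamma|$ unit squares. Summing, we get $\mathsf A\le C\mathsf s+C\epsilon^2|\Gamma|$.

Theorem 1(ii) gives $|\langle\mathbb C\bar q,E\rangle|\le C\sqrt{\mathsf x\mathsf A}$, so $\mathsf x\le2\mathsf G+C\mathsf A$. Combining these bounds with (4.9), we obtain
$$C_2\,\mathsf G\ge\mathsf A+\mathsf x-C\epsilon^2|\Gamma| .$$
Multiply this by a small number $\eta$ and add $(1-C_2\eta)$ times (4.9). This gives
$$\mathsf G\ge(\eta-o(1))(\mathsf A+\mathsf x)-C\eta\,\beta^{-1/2}|\Gamma| .$$
Let $\eta$ tend to zero slowly enough to dominate $1/\beta$ and all the $o(1)$ terms. Then the right side of (4.8) is at least $\mathsf A-o(1)\sqrt\beta\,T(\Gamma)$.

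*Step 6: Conclusion.* Write $\mathsf A_+=\mathsf A$, and let $\mathsf A_-$ be the corresponding quantity for $\{\tau=-1\}$. Adding the estimates for the two phases shows that (4.4) is at most
$$\log Z_*-\mathsf A_+-\mathsf A_--\mathbb EH_\Gamma+o(1)\sqrt\beta\,T(\Gamma).$$
We use $\Phi$ as a competitor in $I(F,\tau)$. On kept triangles its energy is controlled by (4.5). On the others $\Phi=\bar u$, and the energy there is at most $C(|\Gamma|+\mathbb EH_\Gamma)$. Hence $I(F,\tau)\le C(\mathsf A_++\mathsf A_-+\mathbb EH_\Gamma+|\Gamma|)$, which finishes the proof. ∎

### 4.3 Proof of Theorem 2

*Step 1: The bound $\mathcal R\le3$.* Assume first that $\mathcal R\le4$. For each configuration, let $\Gamma$ maximize $\sqrt\beta H_\Gamma-T(\Gamma)$, with a fixed rule for ties.

If $\Gamma=\emptyset$, then $\partial\sigma$ is sparse. By reflection symmetry, such configurations contribute at most $2Z_*$ to $Z(F)$.

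Otherwise the configuration is $\Gamma$-clean and $\beta H_\Gamma\ge\sqrt\beta\,T(\Gamma)$. Given $\Gamma$, there are at most $2^{|\Gamma|+1}$ domain patterns. Proposition 4.2 and (3.1) give
$$Z(F)\le2Z_*+Z_*\sum_{\Gamma\ne\emptyset}2^{|\Gamma|+1}e^{-(\frac12-o(1))\sqrt\beta\,T(\Gamma)}\le3Z_* .$$
Thus $\mathcal R$ never lies in $(3,4]$.

None of our constants depends on $J$. For fixed $N$ and $\beta$, the ratio $\mathcal R$ is continuous in $J$. As $J\to\infty$ only constant spin configurations survive, so $\limsup\mathcal R\le2$. Hence $\mathcal R\le3$ for all $J\ge0$.

*Step 2: Comparison with a sharp-interface energy.* Now let $\Gamma$ maximize the same functional among the sets containing a fixed triangle. Every configuration is then $\Gamma$-clean, with $\sqrt\beta H_\Gamma\ge T(\Gamma)-2N^\kappa$. For the resulting domain pattern $\tau$, the same summation gives
$$\int e^{cI(F,\tau)}\,dZ_F\le Z_*\,e^{\sqrt\beta N^\kappa}.\tag{4.10}$$

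*Step 3: Existence and quasiconvexity of the free energy.* This is a standard tiling argument, cf. [22]. In this step constants may depend on $\beta$, $J$ and the matrices involved.

Put $z_N=N^{-2}\log Z$ and $\bar z=\limsup z_N$. As in Section 3.2, the mean energy per site is bounded locally uniformly in $F$. So the $z_N$ are locally equi-Lipschitz. They also tend to $-\infty$ as $|F|\to\infty$, uniformly in $N$.

Let $v$ be piecewise affine, with $v-Fx$ periodic under $\mathbb Z^2$, and with gradients $F_i$ on polygons of area $p_i$. We claim that
$$\liminf_{N\to\infty}z_N(F)\ge\sum_ip_i\,\bar z(F_i).\tag{4.11}$$

Fix $\eta>0$. For each $i$ take a large period $n$ with $z_n(F_i)\ge\bar z(F_i)-\eta$. Restrict to $\bar\phi\in[0,1]^2$, which changes $Z$ by a power of $n$. By Markov's inequality and translation invariance, the following holds with probability at least $\frac12$. We have $\|\nabla\phi\|^2\le Cn^2$, and the layer of width $\eta n$ along the boundary of the period cell carries at most $C\eta n^2$ of this.

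By Poincaré's inequality, these $\phi$ can be split into classes of $L^2$ diameter at most $\eta^2n^2$, whose number does not depend on $n$. Keep the most probable class and fix $\phi_0$ in it. Replace $\phi$ by $\phi_0+\chi(\phi-\phi_0)$, where $\chi=\min\{1,(1+d)/(\eta n)\}$ and $d$ is the distance to the boundary of the cell.

This map has Jacobian at least $e^{-C\eta n^2}$. If such cells are placed side by side with independent contents, the energy increases by at most $C\eta n^2$ per cell. Fill the $i$-th polygon, dilated by $N$, with these cells, and add $Nv(\cdot/N)$. On the remaining $O(N)$ sites take $\sigma=1$ and $u$ within distance one of $Nv(\cdot/N)$. This proves (4.11) up to an error $C\eta$.

For affine $v$, (4.11) shows that $z_N$ converges. For general $v$, it shows that $\mathcal F_\beta$ is quasiconvex.

*Step 4: Conclusion.* Let $U_\beta$ be a limit point of the matrices $U$ as $N\to\infty$. The bound on $U_\beta-U_0$ follows from (3.4). By Step 1, $Z(U)\ge\frac13\max Z$, so $\mathcal F_\beta(U_\beta)=0$. By frame indifference and reflection symmetry, $\mathcal F_\beta$ vanishes on $\mathcal K_\beta$. By quasiconvexity it vanishes on $\mathcal K_\beta^{qc}$.

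Conversely, (4.10) shows that $\beta\mathcal F_\beta$ dominates a positive multiple of the quasiconvex envelope of $\operatorname{dist}^2(\cdot,\mathcal K_\beta)$. This proves (i). The set $\mathcal K_\beta$ consists of the points of maximal Euclidean norm in $\mathcal K_\beta^{qc}$. Hence the limit point is unique, and $U\to U_\beta$.

For (ii), the isoperimetric inequality on the torus shows that the minority phase of $\tau$ has area at most $C|\partial\tau|^2$. Applying (F4) on the period cell, we find
$$N^2\operatorname{dist}^2\big(F,SO(2)U_+\cup SO(2)U_-\big)\le C\big(I(F,\tau)+I(F,\tau)^2\big).$$
Inserting this into (4.10) gives (ii), since $\kappa<1$.

For (iii), statement (i) gives $N^{-2}\log(Z_*/Z(F))\to0$. By (4.10) and Jensen's inequality, $N^{-2}\mathbb E|\partial\tau|\to0$. Now $\sigma=\tau\sigma^\circ$, and the minus spins of $\sigma^\circ$ have density at most $C\beta^{-2}$. Hence the expected fraction of sites $z$ with $\sigma_{x+z}\ne\sigma_{y+z}$ is asymptotically at most $C\beta^{-2}$. Translation invariance of the Gibbs measure gives (iii). ∎

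## 5 Summary and Discussion

We have shown that the two-well structure of a frame-indifferent lattice Hamiltonian persists at positive temperature. The minimizers of the free energy are exactly those predicted by the continuum theory for two renormalized wells. Estimate (4.10) contains more information. It bounds the probability of a domain pattern by a zero-temperature sharp-interface energy, so lower bounds for that energy transfer to the Gibbs measures.

The result has definite limits. Hypothesis (H3) makes the displacement log-concave once the variants are given, and our argument needs this. We therefore do not cover the quartic product Hamiltonian of [20], nor its non-interpenetration constraint. The dimension enters twice. The determinant is quadratic only in the plane, and the estimate (4.3) for the error of the moving frame loses powers of $r_Q$ in higher dimensions.

Theorem 2(ii) is only a lower bound on the surface free energy. The existence of a limiting twin boundary tension, which would be the thermal analogue of the $\Gamma$-limits in [20, 21], remains open. So does the extension to wells that are not related by symmetry, which is needed for the coexistence of austenite with twinned martensite.
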